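\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\calclayout

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
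\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Limit Shapes of Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all limits, as the degree tends to infinity, of rational maps whose critical points equidistribute to a measure $\mu$ with continuous potential. They are the maps from the sphere onto real trees whose tension is at most $\mu$. We also find, to exponential order, how many of the Catalan$(d)$ maps with prescribed critical points have a given limiting Schwarzian derivative. The exponent is an explicit entropy, which is an upper bound for every choice of critical points and is attained for a random choice.
\end{abstract}

\maketitle

\section{Introduction}

We will measure the shape of a rational map by two quantities.

\begin{definition}\label{invariants}
Let $f$ be a rational map of degree $d\geq2$ with Schwarzian derivative $S_f$, and let $n:=2d-2$. We set
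\[
\delta_f(z,w):=\frac1n\log\frac{|f(z)-f(w)|^2}{|f'(z)|\,|f'(w)|\,|z-w|^2},\qquad Q_f:=-\frac{2}{n^2}\,S_f(z)\,dz^2 .
\]
\end{definition}

Each of these records exactly the class of $f$ modulo postcomposition with M\"obius transformations. For $Z=(z_1,\dots,z_n)\in\Chat^n$, let $\cR(Z)$ be the set of classes with critical points $Z$. Counted with multiplicity, it has $\textrm{Catalan}(d)=\frac1d\binom{2d-2}{d-1}=2^{n+o(n)}$ elements \cite{EH83,Gol91}. (See the Appendix, which also covers repeated points.) Thurston \cite{Thu10} asked the following.

\begin{question}\label{thurston}
What are the shapes of the maps in $\cR(Z)$? Can they be described, and told apart, in conceptual terms?
\end{question}

When $Z$ lies on a circle, Eremenko and Gabrielov \cite{EG02} classified $\cR(Z)$ by nets, that is, by the preimages of a curve through the critical values. Topological nets were characterized in \cite{KT20}. Lazebnik \cite{Laz23} characterized the nets of rational maps, and showed that they approximate every topological net if the degree is allowed to grow. For general $Z$ there are algebraic descriptions of $\cR(Z)$: by equations for the Schwarzian \cite{CGRT16}, and as the joint spectrum of commuting matrices of exponential size \cite{SV03,MTV09,KP23}. These matrices are self-adjoint for real $Z$, but in general they are not even normal.

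In this paper we answer Question \ref{thurston} in the limit of large degree, with no reality assumption. We first fix some terminology.

\begin{notation}
Let $[z,w]:=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}$ be the chordal distance, $D(z,r)$ the closed chordal disc, and $\omega$ the spherical area of total mass $1$. The Laplacian $\Delta$ takes values in measures, and is normalized so that $\Delta\log|z|$ is the unit mass at $0$. The potential of a measure $\lambda$ is $U^\lambda(z):=\int\log[z,w]\,d\lambda(w)$, so $\Delta U^\lambda=\lambda-\lambda(\Chat)\omega$. A positive measure is \emph{admissible} if its potential is finite and continuous. Examples are measures with bounded density on a region or on a smooth curve. Any positive measure dominated by an admissible one is admissible.

Throughout, $\mu$ is an admissible probability measure, and sequences are indexed by $n=2d-2$. We write $\mu_Z$ for the normalized counting measure of $Z$, and $Z_n\to\mu$ if $\mu_{Z_n}\to\mu$ weakly. Measurable quadratic differentials carry the topology of convergence in measure.
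\end{notation}

\begin{definition}\label{shape}
A \emph{shape} is a pseudometric $\delta(z,w)=\dist(g(z),g(w))$, where $g$ is a continuous map of $\Chat$ onto a real tree. We denote by $\cS(\mu)$ the set of shapes satisfying
\[
\Delta\,\delta(\cdot,w)\geq-\mu\quad\textrm{for all }w\in\Chat .
\]
The \emph{tension} $\tau_\delta\leq\mu$ of $\delta\in\cS(\mu)$ is the least positive measure that can replace $\mu$ in this condition. We set $Q_\delta:=(2\partial_z\delta(z,w))^2dz^2$, which does not depend on $w$ (Lemma \ref{welldefined}).
\end{definition}

\begin{thmx}\label{thmA}
Let $f_n$ be rational maps whose critical points satisfy $Z_n\to\mu$. Then there are a subsequence and $\delta\in\cS(\mu)$ such that $\delta_{f_n}\to\delta$ in $L^1(\Chat^2)$ and $Q_{f_n}\to Q_\delta$. Conversely, every $\delta\in\cS(\mu)$ is such a limit, for a sequence of maps with simple critical points.
\end{thmx}

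Our main result says how these limits are shared among the maps with \emph{given} critical points.

\begin{definition}
Let $H(x):=-\frac{1+x}2\log\frac{1+x}2-\frac{1-x}2\log\frac{1-x}2$ for $0\leq x\leq 1$. The \emph{entropy} of $\delta\in\cS(\mu)$ is
\[
\Ent(\delta):=\int H\Big(\frac{d\tau_\delta}{d\mu}\Big)\,d\mu\in[0,\log2].
\]
For a set $\cO$ of quadratic differentials, we put
\[
\Ent(\cO):=\sup\{\Ent(\delta):\delta\in\cS(\mu),\ Q_\delta\in\cO\},\qquad N(Z,\cO):=\#\{f\in\cR(Z):Q_f\in\cO\},
\]
where $\sup\emptyset=-\infty$. All counts include multiplicities.
\end{definition}

\begin{thmx}\label{thmB}\
\begin{enumerate}
\item For every sequence $Z_n\to\mu$ and every closed set $\cO$,
\[
\limsup_{n\to\infty}\frac1n\log N(Z_n,\cO)\leq\Ent(\cO).
\]
\item Let $Z_n$ consist of $n$ independent points with law $\mu$. For every open set $\cO$ and $\eps>0$, with probability tending to $1$,
\[
\frac1n\log N(Z_n,\cO)\geq\Ent(\cO)-\eps .
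\]
\end{enumerate}
\end{thmx}

Thus a typical critical set carries maps with Schwarzian close to any given $Q_\delta$, and we know how many. If $\mu\ll\omega$, then $\Ent(\delta)$ depends only on $Q_\delta$ and has a simple formula (Proposition \ref{ac}).

\begin{rem}
The simplest trees are segments. Let $m:\Chat\to[-1,1]$ satisfy $\int m\,d\mu=0$, and take $g:=U^{m\mu}$. Then $\delta\in\cS(\mu)$, $\tau_\delta=|m|\mu$, and
\[
Q_\delta=\Big(\int\frac{m(\zeta)\,d\mu(\zeta)}{z-\zeta}\Big)^2dz^2,\qquad\Ent(\delta)=\int H(|m|)\,d\mu .
\]
This entropy is the growth rate of the number of ways to give each critical point a sign, with local average $m$. Informally, the sign says whether the critical point is paired with a zero or with a pole (compare \cite{Han15}). For a net of \cite{EG02}, the analogous choice is whether the point opens or closes an arc.

Branching trees are needed even for $\mu=\omega$. Map the three sectors where $\re z^{3/2}\neq0$ to the three legs of a tripod, at distance $c|\re z^{3/2}|(1+|z|^2)^{-3/2}$ from the center. For small $c>0$ this gives a shape in $\cS(\omega)$, and $Q_\delta$ has no continuous square root near $0$.
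\end{rem}

If $\Gamma\subset\C$ is a Jordan curve through the critical values of $f$, then the vertices of the net $f^{-1}(\Gamma)$ are the critical points, and each face lying over the exterior of $\Gamma$ contains one pole. The density theorem of \cite{Laz23} says that rationality puts no constraint on the Hausdorff limits of nets. The following describes the constraints on the joint distribution of vertices and poles.

\begin{corx}\label{corC}\
\begin{enumerate}
\item A measure $\nu$ is the limit distribution of the poles of a sequence of rational maps with critical points $Z_n\to\mu$ if and only if $\nu=\mu+\Delta\delta(\cdot,w)$ for some $\delta\in\cS(\mu)$ and $w\in\Chat$.
\item Let $Z_n\to\mu$ and let $\mathcal N$ be a weak neighborhood of $\mu$. For all but an exponentially small proportion of $f\in\cR(Z_n)$, the normalized counting measure of every fiber $f^{-1}(a)$ lies in $\mathcal N$.
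\end{enumerate}
\end{corx}

\begin{rem}
These results are asymptotic, and do not label the individual maps of a fixed degree. We also do not know whether Theorem \ref{thmB}(2) holds for every sequence $Z_n\to\mu$.
\end{rem}

Real trees are familiar limits of degenerating projective structures \cite{Dum17} and of rational maps of fixed degree \cite{Luo21}, and our use of hyperbolic space follows that tradition. In growing degree, the closest work we know is that of Mart\'inez-Finkelshtein and Rakhmanov \cite{MR11}. They describe the limits of Heine--Stieltjes polynomials by rational quadratic differentials when the singular set is fixed and finite. Here the number of singular points grows with the degree, and the limits form an infinite-dimensional family.

Let us outline the proofs. For Theorem \ref{thmA}, write $f=p/q$. The values of $(p,q)$ on a small disc span a convex body in $\C^2$, and so determine a point of hyperbolic $3$-space. Rescaling by $1/n$ gives a map to a tree. For the converse we embed the tree in hyperbolic space, solve a linear interpolation problem, and identify the shape of the solution by the maximum principle. Multiplying $p$ and $q$ by a suitable common factor then gives a point of multiplicity at least $e^{n\Ent(\delta)-o(n)}$ in one very special fiber $\cR(Z)$.

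The difficulty in Theorem \ref{thmB} is to pass from one fiber to another, since we cannot follow individual maps as $Z$ moves. Instead we show that \emph{minus} the Dirichlet energy of a shape is, up to a term depending only on $\mu$, a limit of plurisubharmonic functions of $(p,q)$ built from resultants. Combined with a Dirichlet principle in the spirit of \cite{Gar84}, this gives plurisubharmonic functions $\Psi$ that peak at any chosen $Q_\delta$. The function $\frac1n\log\sum_{\cR(Z)}e^{n\Psi}$ is then almost subharmonic in each critical point, so its value at any $Z_n\to\mu$ is asymptotically at most its value at a random configuration. Comparison with the special fiber gives the lower bound. Comparison with configurations made of tiny clusters, for which the Gaudin operators are nearly self-adjoint, gives the upper bound.

\section{Proof of Theorem \ref{thmA}}

\begin{notation}\label{pencils}
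We regard a polynomial $P$ of degree at most $m$ as a binary form of degree $m$, and evaluate it at $z\in\Chat$ on a unit vector representing $z$. So, unless we say otherwise, $|P(z)|$ is the usual modulus divided by $(1+|z|^2)^{m/2}$. There is a constant $c(P)$ with
\[
\log|P|=c(P)+\sum_{P(t)=0}\log[\cdot,t].
\]
A \emph{pencil} is a $2$-dimensional space $V$ of forms of degree $d$. We write a basis as a $\C^2$-valued form $s=(p,q)$. Its Wronskian $W=pq'-p'q$ is a form of degree $n$, whose zeros we denote by $Z(V)$. The basis is \emph{normalized} if $c(W)=0$. From now on, $\cR(Z)$ is the multiset of pencils with $Z(V)=Z$.

We define $\delta_V$ and $Q_V$ by the formulas of Definition \ref{invariants} for $f=p/q$, keeping $n=2d-2$ even if $p,q$ have common zeros. Likewise, the fibers of $f$ are understood as the zero sets of the nonzero members of $V$. With $\wedge$ the determinant on $\C^2$ and $s$ normalized,
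\begin{equation}\label{deltaV}
\delta_V(z,w)=\frac2n\log\frac{|s(z)\wedge s(w)|}{[z,w]}-U^{\mu_{Z(V)}}(z)-U^{\mu_{Z(V)}}(w).
\end{equation}
\end{notation}

\begin{rem}\label{hartogs}
We use the compactness theorem and Hartogs' lemma for subharmonic functions \cite[Theorems 3.2.12 and 3.2.13]{Hor94} in the following form. Let $u_n=\frac2n\log|P_n|$, where $P_n$ is a form of degree $d$ on $\Chat$, or of bidegree $(d,d)$ on $\Chat^2$. If $u$ is continuous and $\sup_Bu_n\to\sup_Bu$ for every closed disc or bidisc $B$, then $u_n\to u$ in $L^1$. Indeed, any subsequential limit $\tilde u$ satisfies $\sup_{\textrm{int}\,B}\tilde u\leq\sup_Bu\leq\sup_B\tilde u$, and we may shrink $B$ to a point.
\end{rem}

\begin{lem}\label{welldefined}
Let $\delta\in\cS(\mu)$, $h=\delta(\cdot,w)$ and $h'=\delta(\cdot,w')$. Then $h,h'\in W^{1,2}$, and $\nabla h=\pm\nabla h'$ at almost every point.
\end{lem}

\begin{proof}
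The function $h=(h+U^\mu)-U^\mu$ is a difference of bounded functions with Laplacian at least $-\omega$, so it lies in $W^{1,2}$. The function $h+h'-\delta(w,w')$ is twice the distance from $g(\cdot)$ to the arc joining $g(w)$ to $g(w')$. Almost everywhere on its zero set, $\nabla h=-\nabla h'$. Off its zero set, $h-h'$ is locally constant.
\end{proof}

\begin{notation}
Let $\Hyp$ be the set of Hermitian norms $\|\cdot\|_X$ on $\C^2$ of determinant $1$, with $\dist(X,Y):=2\log\max_v\|v\|_X/\|v\|_Y$. This is hyperbolic $3$-space, and its Busemann functions are $X\mapsto2\log\|\xi\|_X$ for $\xi\neq0$. We have
\begin{equation}\label{duality}
\max_{\|v\|_X\leq1}|\xi\wedge v|=\|\xi\|_X,\qquad\max_{\|v\|_X\leq1,\ \|v'\|_Y\leq1}|v\wedge v'|=e^{\dist(X,Y)/2}.
\end{equation}
For $v\neq0$, the inequality $|\xi\wedge v|<\|v\|_X/n$ holds on a proportion $n^{-2}$ of the sphere $\|\xi\|_X=1$. So, given at most $n$ vectors $v$, there is a $\xi$ with
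\begin{equation}\label{generic}
\|\xi\|_X=1\quad\textrm{and}\quad|\xi\wedge v|\geq\|v\|_X/n\ \textrm{ for each of them.}
\end{equation}
\end{notation}

\begin{lem}\label{trees}
Let $X_n:\Chat\to\Hyp$ be maps such that $\frac1n\dist(X_n(z),X_n(w))$ converges uniformly to a continuous function $\delta$. Then $\delta$ is a shape. Any nonzero vectors $\xi_n$, after rescaling and passing to a subsequence, satisfy
\begin{equation}\label{busemann}
\tfrac2n\log\|\xi_n\|_{X_n(\cdot)}\to\delta(\cdot,w)\quad\textrm{uniformly}
\end{equation}
for some $w$. Conversely, for each $w$ there are $\xi_n$ satisfying \eqref{busemann}.
\end{lem}

\begin{proof}
Since $\Hyp$ is Gromov hyperbolic, $\delta$ satisfies the four-point condition
\[
\delta(x,y)+\delta(z,w)\leq\max\{\delta(x,z)+\delta(y,w),\ \delta(y,z)+\delta(x,w)\}.
\]
So its metric quotient embeds in a real tree \cite[Chapter 2]{Chi01}. Being connected, the quotient is itself a real tree. Let $g$ be the quotient map.

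After rescaling and passing to a subsequence, the left side of \eqref{busemann} converges uniformly to a function $h$ which is $1$-Lipschitz for $\delta$ and has minimum $h(w)=0$. Letting the fourth point in the hyperbolicity inequality tend to infinity gives
\[
\delta(x,w)+h(z)\leq\max\{\delta(x,z)+h(w),\ \delta(w,z)+h(x)\}.
\]
Take $g(z)$ on the arc from $g(w)$ to $g(x)$, at a small distance $t>0$ from $g(w)$. The first entry of the maximum is then smaller than the left side, so $h(x)\geq\delta(x,w)-t$. Hence $h=\delta(\cdot,w)$.

For the converse, choose sets of at most $n$ points $z$ which become dense. For each such $z$ take $v$ with $\|v\|_{X_n(z)}=1$ and $\|v\|_{X_n(w)}$ maximal, and let $\xi_n$ satisfy \eqref{generic} for $X=X_n(w)$. Then \eqref{busemann} follows from \eqref{duality}.
\end{proof}

\begin{definition}\label{bodies}
A sequence $\eta_n\to0$ is \emph{slow} for $Z_n\to\mu$ if $n\eta_n\to\infty$ and $\|U^{\mu_{Z_n}}-U^\mu\|_{L^1}=o(\eta_n^2)$. Such sequences always exist. Given $\eta_n$ and a basis $s$, let $K_n(z)\subset\C^2$ be the absolutely convex hull of $s(D(z,\eta_n))$, and put
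\[
b_n(z,w):=\frac2n\log\max\{|v\wedge v'|:v\in K_n(z),\ v'\in K_n(w)\}.
\]
We also put
\[
\varrho_\mu(z,w):=2\int\log\big([z,\zeta]+[z,w]\big)\,d\mu(\zeta)-U^\mu(z)-U^\mu(w).
\]
By Dini's theorem, $\varrho_\mu(z,w)\to0$ uniformly as $[z,w]\to0$.
\end{definition}

\begin{prop}\label{limits}
Let $V_n$ be pencils with $Z(V_n)\to\mu$ and normalized bases $s_n$. Let $\eta_n$ be slow and $U:=U^\mu$. There are maps $X_n:\Chat\to\Hyp$ such that, uniformly in $z$,
\begin{equation}\label{balls}
K_n(z)\textrm{ lies between two }X_n(z)\textrm{-balls of radii }e^{nU(z)/2+o(n)}.
\end{equation}
After passing to a subsequence, there is $\delta\in\cS(\mu)$ with $\delta\leq\varrho_\mu$ such that:
\begin{enumerate}
\item $\frac1n\dist(X_n(z),X_n(w))\to\delta(z,w)$ and $b_n(z,w)\to\delta(z,w)+U(z)+U(w)$ uniformly;
\item if \eqref{busemann} holds, then $\frac2n\log|\xi_n\wedge s_n|\to U+\delta(\cdot,w)$ in $L^1$, and the zeros of $\xi_n\wedge s_n$ equidistribute to $\mu+\Delta\delta(\cdot,w)$;
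\item $\delta_{V_n}\to\delta$ in $L^1$, and $Q_{V_n}\to Q_\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\mu_n:=\mu_{Z(V_n)}$. Lemma \ref{bezout}, weak convergence and Dini's theorem give, uniformly,
\begin{equation}\label{bupper}
b_n(z,w)\leq2\int\log\big([z,\zeta]+[z,w]+\eta_n\big)\,d\mu_n(\zeta)\leq U(z)+U(w)+\varrho_\mu(z,w)+o(1).
\end{equation}
Cauchy's estimate, applied after rotating $z'$ to $0$, gives
\[
|W(z')|\leq Cn\max_{[z',z'']\leq1/n}|s_n(z')\wedge s_n(z'')|.
\]
Hence $\frac12b_n(z,z)$ is at least the average of $U^{\mu_n}$ over $D(z,\eta_n/2)$, up to $o(1)$. As $\eta_n$ is slow, this average is $U(z)+o(1)$. Thus $b_n(z,z)\to2U(z)$ uniformly.

Let $X_n(z)$ be the norm for which the John ellipsoid of $K_n(z)$ is a ball. By \eqref{duality} its radius is comparable to $e^{nb_n(z,z)/4}$, which proves \eqref{balls}. By \eqref{duality} again,
\[
b_n(z,w)=\tfrac1n\dist(X_n(z),X_n(w))+U(z)+U(w)+o(1).
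\]
Now \eqref{bupper} and the Arzel\`a--Ascoli argument give (1) for a continuous $\delta\leq\varrho_\mu$, and $\delta$ is a shape by Lemma \ref{trees}.

By \eqref{duality} and \eqref{balls}, the maximum of $|\xi_n\wedge s_n|$ on $D(z,\eta_n)$ is $e^{nU(z)/2+o(n)}\|\xi_n\|_{X_n(z)}$. So (2) follows from Remark \ref{hartogs}. Since every $w$ occurs in \eqref{busemann}, and limits of counting measures are positive, we get $\delta\in\cS(\mu)$. The first half of (3) follows from (1), Remark \ref{hartogs} and \eqref{deltaV}.

Finally, take $\xi_n$ as in (2) and treat the forms as ordinary polynomials. The function $y:=(\xi_n\wedge s_n)/\sqrt W$ satisfies $y''/y=-\frac12S_{p/q}$. So $v_n:=\frac2n\,y'/y$ satisfies $Q_{V_n}=(v_n^2+\frac2nv_n')\,dz^2$. Convergence of subharmonic functions in $L^1_{\rm loc}$ implies that of their gradients, so $v_n\to2\partial_z\delta(\cdot,w)$ in $L^1_{\rm loc}$. Moreover $\frac1n|v_n'(z)|\leq2n^{-2}\sum_t|z-t|^{-2}$, with at most $2n$ points $t$ in the sum. The power $3/4$ of this bound has integral $O(n^{-1/2})$ over any bounded set. Hence $Q_{V_n}\to Q_\delta$ in measure.
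\end{proof}

We turn to the converse. Let $m_z^r$ be the normalized area measure of $D(z,r)$, and $m_z^0$ the unit mass at $z$. The following discretization will be used again in Section \ref{secB}.

\begin{lem}\label{discrete}
For each $k\geq2$ there are $\rho=\rho_k\leq k^{-2}$, a maximal $\rho$-separated set $A=A_k\subset\Chat$, and Borel functions $0\leq\chi_a\leq\rho$ $(a\in A)$ with sum $1$, having the following property. Put $r:=\rho^{15}$, and for admissible $\lambda$ put
\[
\lambda_a:=\int\chi_a\,d\lambda,\qquad\lambda^{(k)}:=\sum_{a\in A}\lambda_am_a^r .
\]
Then $U^{\lambda^{(k)}}\to U^\lambda$ uniformly as $k\to\infty$. Also $\sum_a\lambda_a\log[\cdot,a]-U^\lambda\to0$ uniformly outside the interiors of the discs $D(a,r)$.
\end{lem}

\begin{proof}
Let $\chi_a(z)$ be the $m_z^{1/k}$-measure of the Voronoi cell of $a$, so that $\chi_a\leq k^2\rho^2$. Fix $k$. The measure $\sum_a\chi_a(z)m_a^r$ is obtained from $m_z^{1/k}$ by moving mass by at most $2\rho$. For small $t\geq\rho$, its part in $D(x,t)$ contributes $O(k^2t^2|\log t|)$ to its potential at $x$. So if $\rho$ is small enough, the potentials of these two measures differ by at most $1/k$, for all $z$.

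Integrating in $z$ against $\lambda$, we see that $U^{\lambda^{(k)}}(x)$ is within $\lambda(\Chat)/k$ of the average of $U^\lambda$ over $D(x,1/k)$. This proves the first claim. The second follows because $U^{m_a^r}=\log[\cdot,a]+O(r^2)$ off the interior of $D(a,r)$.
\end{proof}

Note that $\rho^{-2}\leq\#A\leq4\rho^{-2}$. In the next two propositions, we let $k=k(n)\to\infty$ so slowly that $\#A\leq\log n$.

\begin{prop}\label{pade}
Let $\theta$ be an admissible probability measure, and let $\delta_0\in\cS(\theta)$ satisfy $\tau_{\delta_0}+\eps\omega\leq\theta$ for some $\eps>0$. For large $n$, choose positive integers $l_a=n\theta_a+O(\log n)$ with $\sum_al_a=2d+1$. Then there are pencils $V_n$ with $Z(V_n)\to\theta$ and $\delta_{V_n}\to\delta_0$, such that for each $a\in A$ some nonzero member of $V_n$ vanishes to order at least $l_a$ at $a$.
\end{prop}

\begin{proof}
There are maps $Y_n:\Chat\to\Hyp$ with $\frac1n\dist(Y_n(z),Y_n(w))\to\delta_0(z,w)$ uniformly. Indeed, a compact real tree retracts onto a finite subtree with arbitrarily small displacement. A finite tree, scaled by $n$ and drawn in a hyperbolic plane with geodesic edges and equal angles at each vertex, is embedded isometrically up to a bounded additive error.

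Order $A$, and use \eqref{generic} to choose vectors $\xi_a$ successively with
\[
\|\xi_a\|_{Y_n(a)}=1,\qquad|\xi_a\wedge\xi_b|\geq\|\xi_b\|_{Y_n(a)}/n\quad\textrm{for all }b<a .
\]
We ask that $\xi_a\wedge s_n$ vanish to order at least $l_a$ at each $a$. These are $2d+1$ linear conditions on $2d+2$ coefficients, so there is a solution $s_n\neq0$. Its components are independent. Otherwise $s_n=Pv$ with $v$ constant and parallel to at most one $\xi_a$, and $P$ would have more than $d$ zeros. Let $V_n$ be the resulting pencil, and scale $s_n$ to be normalized. The Wronskian vanishes to order at least $l_a-1$ at $a$, so $Z(V_n)\to\theta$.

Let $U:=U^\theta$, take $X_n$ from Proposition \ref{limits}, and set $D_n:=\frac1n\dist(X_n,Y_n)$. It suffices to show that $\sup D_n\to0$. Suppose not. Along a subsequence, $D_n-\sup D_n$ converges uniformly to a continuous function $\varphi$. After a rotation, $\varphi$ attains its maximum at $0$, and $L_n:=D_n(0)\to L\in(0,\infty]$. We will show that $\Delta\varphi\geq\eps\omega$ near $0$, which is a contradiction.

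Choose a $Y_n(0)$-orthonormal basis $e_1,e_2$ with $e_1\wedge e_2=1$ and
\[
\|e_1\|_{X_n(0)}=e^{-nL_n/2},\qquad\|e_2\|_{X_n(0)}=e^{nL_n/2},
\]
and write $s_n=pe_1+qe_2$. Put $\kappa:=\min(L,1)/100$ and $\tilde U:=U+\frac12\log(1+|z|^2)$, so that $\Delta\tilde U=\theta$ in $\C$. Choose an open disc $B$ about $0$ so small that the following hold on a neighborhood of $\overline B$ for large $n$: the function $\tilde U$ varies by less than $\kappa$, any two of the norms $X_n(z)$ agree within a factor $e^{\kappa n}$, and so do any two of the norms $Y_n(z)$. By Lemma \ref{trees} we may assume that the uniform limits
\[
h_0:=\lim\tfrac2n\log\|e_1\|_{Y_n(\cdot)},\qquad h_1:=\lim\big(\tfrac2n\log\|e_2\|_{X_n(\cdot)}-L_n\big)
\]
exist. Moreover $h_0$ differs from some $\delta_0(\cdot,w)$ by a constant, so $\Delta h_0\geq-\theta+\eps\omega$.

On the unit ball of $X_n(z)$, the two coordinates with respect to $e_1,e_2$ have maximal moduli $\|e_2\|_{X_n(z)}$ and $\|e_1\|_{X_n(z)}$. For $z\in B$ the first dominates, and so
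\[
e^{nD_n(z)/2}=(1+o(1))\,\|e_2\|_{X_n(z)}\|e_1\|_{Y_n(z)} .
\]
Hence $\varphi=h_0+h_1$ in $B$. It remains to prove that $\Delta h_1\geq\theta$ in $B$.

Write $\xi_a=x_ae_1+y_ae_2$. For distinct $a,b\in A\cap B$ we have $|x_a|\leq e^{\kappa n}$ and $|\xi_a\wedge\xi_b|\geq e^{-\kappa n}/n$. So at most one $a\in A\cap B$ has $|y_a|<e^{-3\kappa n}$, and we discard that point from $A$. At each remaining $a\in A\cap B$, the form $p-c_aq$ vanishes to order at least $l_a$, where $c_a:=x_a/y_a$ satisfies $|c_a|\leq e^{4\kappa n}$.

Let $\Pi$ be a form with $\log|\Pi|=\sum_al_a\log[\cdot,a]$. By Lemma \ref{discrete}, $\frac1n\log|\Pi|\to U$ in $L^1$, and $\frac1n\log|\Pi|\geq U-o(1)$ off the interiors of the discs $D(a,r)$. Now view $p/\Pi$ and $q/\Pi$ as quotients of ordinary polynomials. Since $p=s_n\wedge e_2$, Proposition \ref{limits} shows that
\begin{equation}\label{big}
\tfrac2n\log|p/\Pi|-L_n\to h_1-\tilde U\quad\textrm{in measure on }B,
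\end{equation}
and that the left side is uniformly bounded above off the discs $D(a,r)$. Since $q=e_1\wedge s_n$, on the circles $\partial D(a,r)$ with $a\in B$ we have
\[
\tfrac2n\log|c_aq/\Pi|\leq-L_n-\tilde U+10\kappa+o(1).
\]
The functions $p/\Pi$ and $c_aq/\Pi$ have the same principal part at $a$. Let $\Lambda_n$ be the sum of these principal parts over $a\in A\cap B$. By Cauchy's formula, on $B\setminus\bigcup_aD(a,2r)$,
\[
\tfrac2n\log|\Lambda_n|\leq-L_n-\tilde U+11\kappa+o(1).
\]
The discs $D(a,2r)$ have total area tending to $0$, and $h_1\geq-2\kappa$ on $B$. Hence \eqref{big} still holds when $p/\Pi$ is replaced by $p/\Pi-\Lambda_n$, which is holomorphic in $B$. The left side is then subharmonic, and it is locally uniformly bounded above by the maximum principle. So $h_1-\tilde U$ is subharmonic in $B$, as required.
\end{proof}

\begin{prop}\label{special}
For every $\delta\in\cS(\mu)$ there are pencils $V_n$ with $Z(V_n)\to\mu$ and $\delta_{V_n}\to\delta$, such that $V_n$ has multiplicity at least $e^{n\Ent(\delta)-o(n)}$ in $\cR(Z(V_n))$.
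\end{prop}

\begin{proof}
Fix $0<\eps<1$, and put
\[
\mu':=(1-\eps)\mu+\eps\omega,\qquad\tau':=(1-\eps)\tau_\delta+\eps\omega,\qquad t:=\tau'(\Chat).
\]
Apply Proposition \ref{pade} in degree $\lfloor td\rfloor$, with $\theta=\tau'/t$ and $\delta_0=(1-\eps)\delta/t$. This gives a pencil $V^0$ with $l_a=n\tau'_a+O(\log n)$. Let $P$ be a form of degree $d-\lfloor td\rfloor$ whose zeros lie in $A$ and have orders $j_a=\frac n2(\mu'_a-\tau'_a)+O(\log n)$. Set $V_n:=PV^0$. Then $Z(V_n)\to\mu'$ and $\delta_{V_n}\to(1-\eps)\delta$.

At $a$, every member of $V_n$ vanishes to order at least $j_a$, and some nonzero member vanishes to order at least $j_a+l_a$. By Lemma \ref{multiplicity}, the logarithm of the multiplicity of $V_n$ is at least $n\sum_a\mu'_aH(\tau'_a/\mu'_a)-o(n)$. The function $(x,y)\mapsto xH(y/x)$ is concave, homogeneous and nonnegative. So by Jensen's inequality the sum is at least $(1-\eps)\Ent(\delta)$. A diagonal argument as $\eps\to0$ finishes the proof.
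\end{proof}

\noindent\emph{Proof of Theorem \ref{thmA}:} The first half is Proposition \ref{limits}. For the second half, perturb the pencils of Proposition \ref{special} so that their Wronskians have simple zeros. This is possible because $Z(V)$ and $\delta_V\in L^1$ depend continuously on $V$. \qed

\medskip

We end the section with a compactness property. The \emph{energy} of $\delta\in\cS(\mu)$ is
\[
E(\delta):=\frac1{2\pi}\int|\nabla h|^2=-\int h\,\Delta h,\qquad h=\delta(\cdot,w).
\]
Here and below, gradients and unlabelled integrals refer to the round metric.

\begin{lem}\label{compact}
Let $\mu_k$ be admissible probability measures with $U^{\mu_k}\to U^\mu$ uniformly, and let $\delta_k\in\cS(\mu_k)$. A subsequence converges uniformly to some $\delta\in\cS(\mu)$, and along it $E(\delta_k)\to E(\delta)$ and $Q_{\delta_k}\to Q_\delta$. In particular $\cS(\mu)$ is compact. The function $\Ent$ is upper semicontinuous on it.
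\end{lem}

\begin{proof}
Propositions \ref{limits} and \ref{special} give $\delta_k\leq\varrho_{\mu_k}$, and the hypothesis makes these bounds uniformly small near the diagonal. So the $\delta_k$ are bounded and equicontinuous. The four-point condition and the inequality for the Laplacian pass to the limit. The functions $h_k=\delta_k(\cdot,w)$ have Laplacians of total variation at most $2$, so $\int|\nabla(h_k-h)|^2\leq8\pi\|h_k-h\|_\infty\to0$.

For $0\leq\lambda\leq\mu$, the quantity
\begin{equation}\label{relative}
\int H(d\lambda/d\mu)\,d\mu
\end{equation}
is minus the sum of the relative entropies of $\frac12(\mu\pm\lambda)$ with respect to $\mu$. It is therefore weakly upper semicontinuous in the pair $(\lambda,\mu)$, and it decreases in $\lambda$. Since any weak limit of $\tau_{\delta_k}$ dominates $\tau_\delta$, the last claim follows.
\end{proof}

\section{An Energy Formula for Resultants}

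This section contains the main tool for Theorem \ref{thmB}: a plurisubharmonic function of $s$ whose limit is $-E(\delta)$ plus a constant depending on $\mu$. For other relations between energies and resultants or determinants, see \cite{DeM03} and \cite{BB10}.

\begin{definition}
For a $\C^2$-valued form $\sigma$ of degree $d$, let $\Res(\sigma)$ be the resultant of its two components. For three such forms, put
\[
\Theta(\sigma_1,\sigma_2,\sigma_3):=\frac{\Res(\sigma_1\wedge\sigma_2,\ \sigma_1\wedge\sigma_3)}{\Res(\sigma_1)} .
\]
The denominator is irreducible, and the numerator vanishes wherever the denominator does. So $\Theta$ is a nonzero homogeneous polynomial of degree $6d$.

Given $\eta_n$ and a basis $s$, let $K=K(s)$ be the absolutely convex hull of the forms $s\circ\gamma$, where $\gamma\in SU(2)$ moves each point of $\Chat$ by at most $\eta_n$. We define
\[
G_n(s):=\frac1{d^2}\log\max_{K\times K\times K}|\Theta| .
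\]
\end{definition}

The values at $z$ of the members of $K$ form the body $K_n(z)$ of Definition \ref{bodies}. Since $SU(2)$ acts irreducibly on forms of degree $d$, any neighborhood of the identity spans all linear operators on them. Hence $K$ has nonempty interior in $\C^{2d+2}$, and $G_n$ is finite. As a maximum of a compact family of functions $d^{-2}\log|\textrm{polynomial in }s|$, it is continuous and plurisubharmonic. It is unchanged when $s$ is multiplied by a matrix whose determinant has modulus $1$. The same properties hold for $b_n(z,w)$ as a function of $s$.

\begin{prop}\label{energy}
Along the subsequence of Proposition \ref{limits},
\[
G_n(s_n)\to3\int U\,d\mu-E(\delta).
\]
\end{prop}

\begin{proof}
We use the inequality of Brudnyi and Ganzburg \cite{BG73}: if $P$ is a polynomial of degree $m$ on a convex body in $\mathbb R^N$, then $|P|\leq t^m\max|P|$ on at most a proportion $4Nt$ of the body. In particular,
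\begin{equation}\label{remez}
\textrm{the mean of }\log\max|P|-\log|P|\textrm{ over the body is at most }m(1+\log4N).
\end{equation}
Fix $w$, put $h:=\delta(\cdot,w)$ and $\nu:=\mu+\Delta h$, and take $\xi_n$ as in \eqref{busemann}. Let $\sigma_1,\sigma_2,\sigma_3$ be independent and uniformly distributed in $K$. We claim that the following hold with probability tending to $1$:
\begin{enumerate}
\item[(a)] $\log|\Theta(\sigma_1,\sigma_2,\sigma_3)|=d^2G_n(s_n)+o(n^2)$;
\item[(b)] $\frac1n\log|\sigma_1\wedge\sigma_2|=U+o(1)$ and $\frac2n\log|\xi_n\wedge\sigma_1|=U+h+o(1)$ in $L^1$;
\item[(c)] $\|\sigma_1(z)\|_{X_n(z)}=e^{nU(z)/2+o(n)}$ uniformly in $z\in\Chat$;
\item[(d)] $\sum_t\log|\sigma_1(t)\wedge\sigma_3(t)|=n\sum_tU(t)+o(n^2)$, where $t$ runs over the zeros of $\sigma_1\wedge\sigma_2$.
\end{enumerate}
Claim (a) follows from \eqref{remez} and Markov's inequality. So does (b), because by \eqref{duality} and \eqref{balls} the right sides in (b) are, uniformly in $z$, the largest possible values of the left sides.

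For (c), only the lower bound needs proof. Let $\|\cdot\|_z$ be the norm with unit ball $K_n(z)$, and let $N=4d+4$ be the real dimension of $K$. By the Brunn--Minkowski inequality, the density $F$ of $\sigma_1(z)$ is an even function whose power $1/(N-4)$ is concave on $K_n(z)$. So $F(0)(1-\|v\|_z)^N\leq F(v)\leq F(0)$ there. It follows that $F(0)\,\textrm{vol}\,K_n(z)\leq4N^4$, and
\[
\mathbb P\big(\|\sigma_1(z)\|_z\leq t\big)\leq4N^4t^4 .
\]
By Proposition \ref{limits}, $K_n(z')\subset e^{o(n)}K_n(z)$ whenever $[z,z']\leq2/n$. By Cauchy's estimate, there is then $M=e^{o(n)}$ with $M\geq n^3$ such that
\[
\big|\,\|\sigma(z')\|_z-\|\sigma(z)\|_z\,\big|\leq M[z,z']\quad\textrm{for }\sigma\in K,\ [z,z']\leq1/n .
\]
Take a set of $O(M^6)$ points which is $\frac12M^{-3}$-dense. Outside an event of probability $O(n^4M^{-2})$, we have $\|\sigma_1(z)\|_z\geq M^{-2}$ at all of them. This gives (c).

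For (d), condition on $\sigma_1,\sigma_2$. By (c), the maximum of $|\sigma_1(t)\wedge\sigma(t)|$ over $\sigma\in K$ is $e^{nU(t)+o(n)}$. Now apply \eqref{remez} to each of these $2d$ linear functions of $\sigma_3$.

Fix forms satisfying (a)--(d). For two forms of degree $m$, Poisson's formula reads
\[
\log|\Res(P_1,P_2)|=m\,c(P_1)+\sum_{P_1(t)=0}\log|P_2(t)| .
\]
Note also that $\int U^\lambda d\omega$ is the same for all probability measures $\lambda$. So by (b), the zeros of $\sigma_1\wedge\sigma_2$ equidistribute to $\mu$, and $c(\sigma_1\wedge\sigma_2)=o(n)$. With (d), this gives
\begin{equation}\label{numerator}
d^{-2}\log|\Res(\sigma_1\wedge\sigma_2,\sigma_1\wedge\sigma_3)|\to4\int U\,d\mu .
\end{equation}

Next choose $\xi_n'$ with $\xi_n\wedge\xi_n'=1$. Put $P_1:=\xi_n\wedge\sigma_1$ and $P_2:=\xi'_n\wedge\sigma_1$, so that $|\Res(\sigma_1)|=|\Res(P_1,P_2)|$. By (b), the zeros of $P_1$ equidistribute to $\nu$, and $c(P_1)/d\to\int h\,d\omega$. At a zero $t$ of $P_1$ we have $\sigma_1(t)=-P_2(t)\xi_n$. Taking $X_n(t)$-norms and using (c), we find that $\frac1d\log|P_2(t)|=U(t)-h(t)+o(1)$ uniformly. Therefore
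\begin{equation}\label{denominator}
d^{-2}\log|\Res(\sigma_1)|\to\int h\,d\omega+\int(U-h)\,d\nu=\int U\,d\mu+E(\delta),
\end{equation}
where we used $\int U\,\Delta h=\int h\,d(\mu-\omega)$. Subtract \eqref{denominator} from \eqref{numerator} and use (a).
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{secB}

\begin{definition}
A \emph{test functional} is a function of the form
\[
\psi(\delta)=\beta\Big(\int\delta\,d\lambda-E(\delta)\Big),
\]
where $\beta>0$ and $\lambda$ is a finite positive measure on $\Chat^2$.
\end{definition}

The two signs in this definition are those allowed by plurisubharmonicity. They still leave enough freedom to single out any $Q_\delta$.

\begin{lem}\label{peak}
Let $\delta_0\in\cS(\mu)$, let $\cO$ be an open set containing $Q_{\delta_0}$, and let $0<\eps<1$. There is a test functional $\psi$ such that, for all $\delta\in\cS(\mu)$,
\[
\psi(\delta)\leq\psi(\delta_0)+\eps,\qquad\textrm{and}\qquad\psi(\delta)\leq\psi(\delta_0)-1\ \textrm{ if }Q_\delta\notin\cO .
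\]
\end{lem}

\begin{proof}
Write $h=\delta(\cdot,w)$ and $h_0=\delta_0(\cdot,w)$, and put $J(\delta):=\frac1{2\pi}\int\min_\pm|\nabla h\pm\nabla h_0|^2$. The energy is bounded on $\cS(\mu)$, so
\[
\|Q_\delta-Q_{\delta_0}\|_{L^1}=\int|\nabla h-\nabla h_0|\,|\nabla h+\nabla h_0|\leq CJ(\delta)^{1/2}.
\]
We can therefore fix $\beta$ so that $\beta J(\delta)\geq2$ whenever $Q_\delta\notin\cO$.

Let $v$ be a smooth vector field with flow $\Phi_t$. For $t>0$, define $\lambda$ by
\[
\int\delta\,d\lambda:=\frac1{\pi t}\int\delta(z,\Phi_tz).
\]
For almost every $z$, and all $w'$ in a countable dense set, Lemma \ref{welldefined} gives
\[
|\delta(\Phi_tz,w')-\delta(z,w')|\leq\int_0^t|\langle\nabla h,v\rangle|(\Phi_uz)\,du .
\]
Letting $w'\to z$ and integrating, we get $\int\delta\,d\lambda\leq(1+C_vt)\frac1\pi\int|\langle\nabla h,v\rangle|$ for $t\leq1$. On the other hand,
\[
\int\delta_0\,d\lambda\geq\frac1{\pi t}\int|h_0\circ\Phi_t-h_0|\longrightarrow\frac1\pi\int|\langle\nabla h_0,v\rangle|\quad\textrm{as }t\to0 .
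\]
Now $\frac1\pi\int|\langle\nabla h,\nabla h_0\rangle|-E(\delta)=E(\delta_0)-J(\delta)$. Choose $v$ close to $\nabla h_0$ in $L^2$, and then $t$ small. We obtain $\psi(\delta)\leq\beta E(\delta_0)-\beta J(\delta)+\eps/2$ for all $\delta\in\cS(\mu)$, and $\psi(\delta_0)\geq\beta E(\delta_0)-\eps/2$.
\end{proof}

The next lemma is a form of Hartogs' lemma in a growing number of variables.

\begin{lem}\label{averaging}
Let $F_n:\Chat^n\to\mathbb R$ be continuous and symmetric, with $\Delta F_n\geq-\frac cn\omega$ in each variable separately. Let $Z_n\to\mu$, and let $Z_n'$ consist of $n$ independent points with admissible law $\mu'$. Then
\[
F_n(Z_n)\leq\mathbb EF_n(Z_n')+c\|U^\mu-U^{\mu'}\|_\infty+o(1),\qquad\mathbb E\,|F_n(Z'_n)-\mathbb EF_n(Z_n')|\to0 .
\]
\end{lem}

\begin{proof}
A continuous function with Laplacian at least $-\frac cn\omega$ is a constant plus $\frac cnU^\theta$, for some probability measure $\theta$. Changing one factor at a time, we deduce that for probability measures $\lambda_j$ and admissible probability measures $\lambda_j'$,
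\begin{equation}\label{swap}
\int F_n\,d(\lambda_1\otimes\dots\otimes\lambda_n)-\int F_n\,d(\lambda'_1\otimes\dots\otimes\lambda'_n)\leq\frac cn\sum_j\sup\big(U^{\lambda_j}-U^{\lambda_j'}\big).
\end{equation}
For small $t>0$, let $F_n^t(Z)$ be the integral of $F_n$ against $m_{z_1}^t\otimes\dots\otimes m_{z_n}^t$. Since $U^{m_z^0}\leq U^{m_z^t}+O(t^2)$, we have $F_n\leq F_n^t+O(t^2)$. The map $z\mapsto U^{m_z^t}$ is Lipschitz for the uniform norm. So by \eqref{swap} and symmetry, $F_n^t(Z)$ is a Lipschitz function of $\mu_Z$ for the transport distance, with a constant depending on $t$ but not on $n$. By the law of large numbers,
\[
F_n^t(Z_n)=\int F_n^t\,d\mu^{\otimes n}+o(1)=\int F_n\,d(\mu^t)^{\otimes n}+o(1),\qquad\mu^t:=\int m_z^t\,d\mu(z).
\]
By \eqref{swap}, the integral of $F_n$ here is at most $\mathbb EF_n(Z_n')+c\|U^{\mu^t}-U^{\mu'}\|_\infty$. As $U^{\mu^t}\to U^\mu$ uniformly when $t\to0$, the first claim follows.

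For the second claim, reveal the points $z_j'$ one at a time. The martingale differences of $F_n(Z_n')$ have the form $\frac cn\big(U^{\theta_j}(z'_j)-\int U^{\theta_j}d\mu'\big)$, where the probability measure $\theta_j$ depends on the earlier points. Replace $U^{\theta_j}\leq0$ by $\max(U^{\theta_j},-M)$. The new differences have a sum of $L^2$ norm $O(Mn^{-1/2})$. The replacement changes the sum in $L^1$ by at most
\[
2c\,\sup_w\int(-\log[z,w]-M)^+\,d\mu'(z),
\]
and this tends to $0$ as $M\to\infty$ by Dini's theorem.
\end{proof}

\begin{notation}
To avoid repeated extraction of subsequences, fix a nonprincipal ultrafilter $\cU$ on the indices $n$. For a sequence $\bZ=(Z_n)\to\mu$ and $\delta\in\cS(\mu)$, put
\[
e_\bZ(\delta):=\inf_{\mathcal V}\ \lim_\cU\frac1n\log\#\{V\in\cR(Z_n):(\delta_V,Q_V)\in\mathcal V\}\ \leq\log2,
\]
where $\mathcal V$ runs over the neighborhoods of $(\delta,Q_\delta)$. For a test functional $\psi$, put
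\[
\cP_\bZ(\psi):=\sup_{\delta\in\cS(\mu)}\big(e_\bZ(\delta)+\psi(\delta)\big).
\]
\end{notation}

The pairs $(\delta,Q_\delta)$ form a compact set by Lemma \ref{compact}. By Proposition \ref{limits}, any finite open cover of this set contains all the pairs $(\delta_V,Q_V)$ with $V\in\cR(Z_n)$, once $n$ is large. Hence
\begin{equation}\label{local}
\lim_\cU\frac1n\log N(Z_n,\cO)\
\begin{cases}
\leq\sup\{e_\bZ(\delta):Q_\delta\in\cO\}&\textrm{if $\cO$ is closed,}\\
\geq\sup\{e_\bZ(\delta):Q_\delta\in\cO\}&\textrm{if $\cO$ is open.}
\end{cases}
\end{equation}

\begin{prop}\label{comparison}
For each test functional $\psi$ there is a constant $C_\psi$ with the following property. Let $\bZ\to\mu$, let $\mu'$ be an admissible probability measure, and let $\mathcal B_n\subset\Chat^n$ be Borel sets whose $(\mu')^{\otimes n}$-measures are bounded away from $0$. Then there is $\bZ'\to\mu'$ with $Z_n'\in\mathcal B_n$ and
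\[
\cP_\bZ(\psi)\leq\cP_{\bZ'}(\psi)+C_\psi\|U^\mu-U^{\mu'}\|_\infty .
\]
\end{prop}

\begin{proof}
Choose $\eta_n$ slow for $\bZ$, and such that $\mathbb E\|U^{\mu_{Z_n'}}-U^{\mu'}\|_{L^1}=o(\eta_n^2)$ when $Z'_n$ has law $(\mu')^{\otimes n}$. Define
\[
\Psi_n(s):=\beta\Big(\int b_n\,d\lambda+G_n(s)\Big),\qquad F_n(Z):=\frac1n\log\sum_{V\in\cR(Z)}e^{n\Psi_n(s_V)},
\]
where $s_V$ is any normalized basis of $V$. The function $\Psi_n$ is continuous and plurisubharmonic, and $\Psi_n(as)=\Psi_n(s)+\alpha_n\log|a|$ with $0<\alpha_n\leq c/n$, where $c$ depends only on $\psi$. The function $F_n$ is continuous and symmetric.

We check that $\Delta F_n\geq-\frac cn\omega$ in $z_1$. Fix the other points, and let $W_1$ be a form with these zeros and $c(W_1)=0$. Away from finitely many values of $z_1$, the members of $\cR(Z)$ are locally holomorphic functions of $z_1$. Choose holomorphic bases $s(z_1)$ for them with Wronskian $(z-z_1)W_1$. Then $(1+|z_1|^2)^{-1/4}s(z_1)$ is normalized. So $F_n+\frac{\alpha_n}4\log(1+|z_1|^2)$ equals $\frac1n\log\sum e^{n\Psi_n(s(z_1))}$, which is subharmonic. The exceptional values are removable by continuity.

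By Lemma \ref{averaging}, we can choose $Z_n'\in\mathcal B_n$ such that $\bZ'\to\mu'$, the sequence $\eta_n$ is slow for $\bZ'$, and
\begin{equation}\label{Fcompare}
F_n(Z_n)\leq F_n(Z'_n)+c\|U^\mu-U^{\mu'}\|_\infty+o(1).
\end{equation}
Suppose $V_n\in\cR(Z_n)$ and $\delta_{V_n}\to\delta$ along a subsequence. Then Propositions \ref{limits} and \ref{energy} give $\Psi_n(s_{V_n})\to\psi(\delta)+I(\mu)$, where
\[
I(\mu):=3\beta\int U^\mu d\mu+\beta\int\big(U^\mu(z)+U^\mu(w)\big)\,d\lambda(z,w).
\]
Consequently, for large $n$, $\Psi_n(s_V)$ is as close as we like to $\psi(\delta)+I(\mu)$ whenever $V\in\cR(Z_n)$ and $(\delta_V,Q_V)$ lies in a small enough neighborhood of $(\delta,Q_\delta)$. Covering by finitely many such neighborhoods, as for \eqref{local}, we get
\[
\lim_\cU F_n(Z_n)=\cP_\bZ(\psi)+I(\mu).
\]
The same holds for $\bZ'$ and $\mu'$. Since $|I(\mu)-I(\mu')|\leq\beta(6+2\lambda(\Chat^2))\|U^\mu-U^{\mu'}\|_\infty$, the result follows from \eqref{Fcompare}.
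\end{proof}

\begin{prop}\label{clusters}
For every $\bZ\to\mu$ and every test functional $\psi$,
\[
\cP_\bZ(\psi)\leq\max_{\delta\in\cS(\mu)}\big(\Ent(\delta)+\psi(\delta)\big).
\]
\end{prop}

\begin{proof}
Fix a large $k$, and take $A$, $\rho$, $r$ and $\mu^{(k)}=\sum\mu_am_a^r$ from Lemma \ref{discrete}. Apply Proposition \ref{comparison} with $\mu'=\mu^{(k)}$, letting $\mathcal B_n$ be the set of configurations in $\bigcup_aD(a,r)$. We obtain $\bZ'\to\mu^{(k)}$ and $\delta_k\in\cS(\mu^{(k)})$ with $e_{\bZ'}(\delta_k)>-\infty$ and
\begin{equation}\label{reduction}
\cP_\bZ(\psi)\leq e_{\bZ'}(\delta_k)+\psi(\delta_k)+\eps_k,\qquad\eps_k\to0\textrm{ as }k\to\infty .
\end{equation}
We will find $x_a\in[0,1]$ which control both the tension of $\delta_k$ and $e_{\bZ'}(\delta_k)$. The constants $C$ below are absolute.

Let $n_a$ be the number of points of $Z_n'$ in $D(a,r)$, so $n_a/n\to\mu_a$. In the notation of Theorem \ref{gaudin}, put
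\[
\Omega_a:=\sum_{\alpha=1}^3\Big(\sum_{z_j'\in D(a,r)}J_j^\alpha\Big)^2 .
\]
This is the Casimir operator of the $n_a$ tensor factors belonging to $a$. It is Hermitian, and its eigenvalues on those factors are the numbers $l(l+2)$ with $0\leq l\leq n_a$ and $l\equiv n_a \bmod 2$. Their multiplicities are at most $(l+1)\binom{n_a}{(n_a-l)/2}\leq(n+1)e^{n_aH(l/n_a)}$.

Let $\zeta$ be a coordinate obtained by rotating $a$ to $0$, and consider the annulus $\rho^8\leq|\zeta|\leq2\rho^8$. There, $\zeta/(\zeta-\zeta_j)$ equals $1+O(\rho^7)$ for the points $\zeta_j$ of $Z_n'$ in $D(a,r)$, and $O(\rho^7)$ for the others. So on this annulus
\begin{equation}\label{casimir}
\|\zeta^2T(\zeta)-n^{-2}\Omega_a\|\leq C\rho^7 .
\end{equation}
Let $M_a$ be the operator $\zeta^2T(\zeta)$ at $\zeta=\rho^8$, and let $u_a(V)$ be its eigenvalue $\zeta^2Q_V(\zeta)$. By \eqref{casimir}, $u_a(V)$ lies within $C\rho^7$ of $[0,\infty)$. Also $|\zeta^2Q_V(\zeta)-u_a(V)|\leq C\rho^7$ throughout the annulus, since this difference is an eigenvalue of $\zeta^2T(\zeta)-M_a$.

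The $Q_V$ are holomorphic and uniformly bounded near the annulus, so convergence in measure implies uniform convergence on it. Thus $u_a(V)$ tends to a limit $u_a$ as $Q_V\to Q_{\delta_k}$. With $t_a:=\max(\re u_a,0)^{1/2}$, we obtain for large $k$
\begin{equation}\label{field}
|\zeta|\,|Q_{\delta_k}(\zeta)|^{1/2}\leq t_a+\rho^3\quad\textrm{on the annulus.}
\end{equation}
Set $x_a:=\min(t_a/\mu_a,1-\rho)$ if $\mu_a\geq\rho^3$, and $x_a:=0$ otherwise.

\emph{The tension.} Let $h=\delta_k(\cdot,w)$. Let $\phi_a$ be a smooth decreasing function of $|\zeta|$, equal to $1$ for $|\zeta|\leq\rho^8$ and to $0$ for $|\zeta|\geq2\rho^8$. Integration by parts and \eqref{field} give $|\int\phi_a\Delta h|\leq t_a+\rho^3$. Also $\int\phi_a\Delta h\geq-\mu_a$. In every case, then,
\[
\int\phi_a\,\Delta h\geq-\mu_ax_a-\rho\mu_a-\rho^3 .
\]
The measure $\Delta h$ has total variation at most $2$, and it is nonnegative off the discs $D(a,r)$. Since $\#A\leq4\rho^{-2}$, every Lipschitz function $\phi\geq0$ satisfies
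\begin{equation}\label{tension}
\int\phi\,\Delta\delta_k(\cdot,w)\geq-\sum_a\phi(a)\mu_ax_a-O_\phi(\rho).
\end{equation}

\emph{The count.} The function $H(\sqrt u)=\log2-\sum_{i\geq1}u^i/(2i(2i-1))$ is concave and decreasing. Let $-\gamma_a$ be its derivative at $x_a^2$ if $x_a>0$, and put $\gamma_a:=0$ if $x_a=0$. Then $0\leq\gamma_a\leq1/\rho$, and
\begin{equation}\label{tangent}
H(y)+\gamma_ay^2\leq H(x_a)+\gamma_ax_a^2\quad\textrm{for all }y\in[0,1].
\end{equation}
Put $c_a:=\gamma_a/\mu_a$, with $c_a:=0$ if $x_a=0$. Then $\sum_ac_a\leq4\rho^{-6}$.

If a matrix $M$ has eigenvalues $\lambda_i$, then $\sum e^{\re\lambda_i}\leq\tr e^{(M+M^*)/2}$. This follows from Jensen's inequality in an orthonormal basis that makes $M$ triangular. Apply it to $M=n\sum c_aM_a$, use \eqref{casimir}, and extend the trace from the invariant subspace to the whole tensor product. With \eqref{tangent}, this gives
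\begin{align*}
\sum_{V\in\cR(Z_n')}\exp\Big(n\sum_ac_a\re u_a(V)\Big)&\leq e^{Cn\rho}\,\tr\exp\Big(\frac1n\sum_ac_a\Omega_a\Big)\\
&\leq\exp\Big(n\sum_a\mu_a\big(H(x_a)+\gamma_ax_a^2\big)+Cn\rho+o(n)\Big).
\end{align*}
On the other hand $c_a\re u_a\geq\mu_a\gamma_ax_a^2$. Keeping only those $V$ for which $Q_V$ is close to $Q_{\delta_k}$, we conclude that
\begin{equation}\label{count}
e_{\bZ'}(\delta_k)\leq\sum_a\mu_aH(x_a)+C\rho .
\end{equation}

Now let $k\to\infty$. We have $\sum\mu_am_a^0\to\mu$. Along a subsequence, $\sum\mu_ax_am_a^0$ tends to a measure $\tau\leq\mu$, and by Lemma \ref{compact} we have $\delta_k\to\delta\in\cS(\mu)$ and $\psi(\delta_k)\to\psi(\delta)$. By \eqref{tension}, $\tau_\delta\leq\tau$. The semicontinuity and monotonicity of \eqref{relative} then give $\limsup\sum\mu_aH(x_a)\leq\Ent(\delta)$. The result follows from \eqref{reduction} and \eqref{count}.
\end{proof}

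\noindent\emph{Proof of Theorem \ref{thmB}:} (1) Let $\delta_0\in\cS(\mu)$, let $\cO'$ be an open set containing $Q_{\delta_0}$, and take $\psi$ from Lemma \ref{peak}. Proposition \ref{clusters} gives
\[
e_\bZ(\delta_0)\leq\max_\delta\big(\Ent(\delta)+\psi(\delta)-\psi(\delta_0)\big)\leq\max\{\Ent(\cO')+\eps,\ \log2-1\}=\Ent(\cO')+\eps .
\]
Let $\eps\to0$ and shrink $\cO'$. By Lemma \ref{compact} we get $e_\bZ(\delta_0)\leq\Ent(\{Q_{\delta_0}\})$. So for closed $\cO$, \eqref{local} bounds the $\cU$-limit of $\frac1n\log N(Z_n,\cO)$ by $\Ent(\cO)$. Since $\cU$ was arbitrary, (1) follows.

(2) It suffices to treat $\delta_0\in\cS(\mu)$ with $Q_{\delta_0}\in\cO$ and $0<\eps<1/4$, and to show that the sets
\[
\mathcal B_n:=\big\{Z:\tfrac1n\log N(Z,\cO)<\Ent(\delta_0)-3\eps\big\}
\]
have $\mu^{\otimes n}$-measure tending to $0$. Suppose instead that their measures are bounded below along an infinite set of indices. Choose $\cU$ containing that set, and replace $\mathcal B_n$ by $\Chat^n$ for the other indices.

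Proposition \ref{special} provides $\bZ\to\mu$ with $e_\bZ(\delta_0)\geq\Ent(\delta_0)$. Take $\psi$ from Lemma \ref{peak}, and apply Proposition \ref{comparison} with $\mu'=\mu$. We obtain $\bZ'\to\mu$ with $Z_n'\in\mathcal B_n$, and $\delta\in\cS(\mu)$ with
\[
e_{\bZ'}(\delta)+\psi(\delta)\geq\Ent(\delta_0)+\psi(\delta_0)-\eps .
\]
Since $e_{\bZ'}(\delta)\leq\log2<1-\eps$, we have $\psi(\delta)>\psi(\delta_0)-1$, and so $Q_\delta\in\cO$. Since $\psi(\delta)\leq\psi(\delta_0)+\eps$, we also have $e_{\bZ'}(\delta)\geq\Ent(\delta_0)-2\eps$. By \eqref{local}, this contradicts $Z_n'\in\mathcal B_n$. \qed

\medskip

\noindent\emph{Proof of Corollary \ref{corC}:} The fibers of $f_n$ are the zero sets of the forms $\xi\wedge s_n$, and any fiber becomes the set of poles after postcomposition. So (1) follows from Theorem \ref{thmA}, Lemma \ref{trees} and Proposition \ref{limits}(2).

For (2), note that $Q_\delta=0$ forces $\delta=0$. By Lemma \ref{trees} and Proposition \ref{limits}, there is therefore an open set $\cO\ni0$ such that, for large $n$, every $f\in\cR(Z_n)$ with $Q_f\in\cO$ has all its fibers in $\mathcal N$. If $\Ent(\delta)=\log2$, then $\tau_\delta=0$, so each $\delta(\cdot,w)$ is subharmonic on $\Chat$ and again $\delta=0$. By Lemma \ref{compact}, the complement of $\cO$ has entropy less than $\log2$. Now apply Theorem \ref{thmB}(1). \qed

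\medskip

We finish by computing the entropy when the critical points have a density. A subscript ac denotes the absolutely continuous part with respect to $\omega$.

\begin{prop}\label{ac}
Suppose $\mu\ll\omega$. Let $\delta\in\cS(\mu)$, and let $\nu=\mu+\Delta\delta(\cdot,w)$ be any of the associated distributions of poles. Then $\tau_\delta=|\nu_{\rm ac}-\mu|$, and this measure depends only on $Q_\delta$. In particular $\nu_{\rm ac}\leq2\mu$, and
\[
\Ent(\{Q_\delta\})=\Ent(\delta)=\int H\Big(\Big|\frac{d\nu_{\rm ac}}{d\mu}-1\Big|\Big)\,d\mu .
\]
\end{prop}

\begin{proof}
We use \cite[Theorem 1.1]{APR20}: if $\Delta u$ is a measure, then $(\Delta u)_{\rm ac}=0$ almost everywhere on $\{\nabla u=0\}$. So if $\Delta h$ and $\Delta h'$ are measures, then $(\Delta h)_{\rm ac}=\pm(\Delta h')_{\rm ac}$ almost everywhere on $\{\nabla h=\pm\nabla h'\}$. For $h=\delta(\cdot,w)$, this shows that $|(\Delta h)_{\rm ac}|=|\nu_{\rm ac}-\mu|$ depends only on $Q_\delta$.

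Let $h_i=\delta(\cdot,w_i)$ for a dense sequence $w_i$. The tension is the supremum of the negative parts of the $\Delta h_i$, and these are absolutely continuous. So it suffices to show that, at almost every point where $\nabla h\neq0$, both $\nabla h$ and $-\nabla h$ occur among the $\nabla h_i$.

Suppose not. Then, after rotating the plane, there are $c>0$ and a set $F$ of positive area on which $\partial_xh_i\geq c$ for all $i$. On almost every horizontal line, the $h_i$ are absolutely continuous, and the $|\partial_xh_i|$ agree with one locally integrable function. By the Lebesgue differentiation theorem on such a line, there are $z\in F$ and $t>0$ with $h_i(z+t)-h_i(z)\geq ct/2$ for all $i$. Letting $w_i\to z+t$ gives $-\delta(z,z+t)\geq ct/2$, which is absurd.
\end{proof}

\appendix
\section{}

We collect here the algebraic facts used above. The Wronski map, from the Grassmannian of pencils to the projective space of forms of degree $n$, is finite and flat of degree Catalan$(d)$ (see \cite{EH83}, \cite{Pur10}). The multiset $\cR(Z)$ is its fiber, with multiplicities given by local degrees, and it depends continuously on $Z$. A common zero of $p$ and $q$ is a multiple zero of $W$. So when the points of $Z$ are distinct, the pencils in $\cR(Z)$ are exactly the classes of rational maps of degree $d$ with critical points $Z$.

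\begin{lem}\label{multiplicity}
Let $V$ be a pencil and $A$ a finite set. Suppose that at each $a\in A$ all members of $V$ vanish to order at least $j_a$, and some nonzero member vanishes to order at least $j_a+l_a$, where $l_a\geq1$. Put $N_a:=2j_a+l_a-1$. Then the multiplicity of $V$ in $\cR(Z(V))$ is at least
\[
\prod_a\frac1{N_a+1}\binom{N_a}{j_a}\geq\prod_a\frac{e^{N_aH((l_a-1)/N_a)}}{(N_a+1)^2}.
\]
\end{lem}

\begin{proof}
By \cite[Corollary 2.6]{Pur10}, the $m$ equations saying that $W$ vanishes to order $m$ at $a$ define the cycle $\sum_{|\lambda|=m}f^\lambda X_\lambda(a)$. Here $X_\lambda(a)$ is the Schubert variety of pencils with vanishing orders at least $(\lambda_2,\lambda_1+1)$ at $a$, and $f^\lambda$ is the number of standard Young tableaux of shape $\lambda$. The fiber is a proper intersection of such complete intersections. So the multiplicity of $V$ is at least $\prod_af^{\lambda(a)}$, where $\lambda(a)$ records the exact vanishing orders of $V$ at $a$. This partition contains $(j_a+l_a-1,j_a)$, which has $\frac{l_a}{j_a+l_a}\binom{N_a}{j_a}$ standard tableaux.
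\end{proof}

Let $\mathcal I\subset(\C^2)^{\otimes n}$ be the subspace of $SL_2(\C)$-invariant vectors. By Schur--Weyl duality, it is the irreducible representation of the symmetric group with partition $(d-1,d-1)$. Let $J_j^1,J_j^2,J_j^3$ be the Pauli matrices acting on the $j$th factor. The following is the Bethe ansatz for the Gaudin model \cite{SV03,MTV09}. It is also contained in \cite[Theorem 1.3]{KP23}.

\begin{thm}\label{gaudin}
For $\zeta\in\C\setminus Z$, the operators
\[
T(\zeta):=\frac1{n^2}\sum_{\alpha=1}^3\Big(\sum_{j=1}^n\frac{J_j^\alpha}{\zeta-z_j}\Big)^2
\]
on $\mathcal I$ commute. Their joint eigenvalues, with algebraic multiplicities, are the functions $Q_V(\zeta)$ for $V\in\cR(Z)$. Terms with $z_j=\infty$ are omitted.
\end{thm}

\begin{lem}\label{bezout}
If $s$ is a normalized basis of $V\in\cR(Z)$, then
\[
|s(z)\wedge s(w)|\leq[z,w]\prod_{j=1}^n\max\big([z,z_j],[w,z_j]\big).
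\]
\end{lem}

\begin{proof}
By rotation and continuity, we may assume that $w=0$ and that all $z_j$ are finite. Work with ordinary polynomials, and scale $s$ so that $W$ is monic. The formula of Karp and Purbhoo for the Pl\"ucker coordinates of $V$ \cite[Theorem 1.3]{KP23}, applied to one-row partitions, says that $(s(0)\wedge s(z))/z$ is an eigenvalue on $\mathcal I$ of
\[
\sum_{I\subset\{1,\dots,n\}}\frac{z^{|I|}}{|I|+1}\,\textrm{Sym}_I\prod_{j\notin I}(-z_j),
\]
where $\textrm{Sym}_I$ is the average of the permutations of the factors in $I$. Let $P$ be a uniformly random orthogonal projection of rank one on $\C^2$. Since $\mathbb EP^{\otimes m}=\textrm{Sym}/(m+1)$, this operator equals $\mathbb E\bigotimes_j(zP-z_j)$.

Put $c:=(1+|z|^2)^{1/4}$. The matrix $c^{-1}P+c(1-P)$ has determinant $1$, so its $n$th tensor power acts trivially on $\mathcal I$. We may therefore replace the $j$th factor by $c^{-1}(z-z_j)P-cz_j(1-P)$, whose norm is
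\[
c\,(1+|z_j|^2)^{1/2}\max([z,z_j],[0,z_j]).
\]
Multiply these norms, and divide by $(1+|z|^2)^{d/2}\prod_j(1+|z_j|^2)^{1/2}$ to return to the conventions of Notation \ref{pencils}.
\end{proof}

\end{document}
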